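\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Basic Situation}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Ig}{\mathrm{Ig}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
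\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title{Density of $p$-power Hecke orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\scshape Abstract.} Let $x=(A,\lambda)$ be a non-supersingular principally polarized abelian variety of dimension $g$ over $\overline{\mathbb F}_p$. Let $\cH_p(x)$ be its orbit under symplectic isogenies of $p$-power degree. We prove that $\cH_p(x)$ is Zariski dense in the Newton stratum of $x$ if and only if the rational numbers are the only elements of $\End(A)\otimes\Q$ that act as $p$-adic scalars on all non-simple isoclinic parts of $A[p^\infty]$. For $A$ ordinary and $g\ge2$, the orbit is finite if $A$ is isogenous to a power of an elliptic curve, and is dense in the moduli space otherwise.

\medskip

\noindent{\scshape R\'esum\'e.} Soit $x=(A,\lambda)$ une vari\'et\'e ab\'elienne principalement polaris\'ee non supersinguli\`ere de dimension $g$ sur $\overline{\mathbb F}_p$. Nous d\'emontrons que son orbite sous les isog\'enies symplectiques de degr\'e une puissance de $p$ est Zariski dense dans sa strate de Newton si et seulement si les rationnels sont les seuls \'el\'ements de $\End(A)\otimes\Q$ agissant par des scalaires $p$-adiques sur toutes les parties isoclines non simples de $A[p^\infty]$. Pour $A$ ordinaire et $g\ge2$, l'orbite est finie si $A$ est isog\`ene \`a une puissance d'une courbe elliptique, et dense dans l'espace de modules sinon.

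\section{Introduction}

Fix a prime $p$, an algebraic closure $k$ of $\mathbb F_p$, and an integer $g\ge1$. Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ over $k$. Let $x=(A,\lambda)\in\mathcal A_g(k)$, and let $\cN(x)\subseteq\mathcal A_g$ be the locus of points that have the same Newton polygon as $x$. For a prime $\ell$, the \emph{$\ell$-power Hecke orbit} $\cH_\ell(x)\subseteq\cN(x)$ consists of those $(A',\lambda')$ for which there is an isogeny $f\colon A\to A'$ with $f^*\lambda'=\ell^n\lambda$ for some $n\ge0$.

The $p$-divisible group $A[p^\infty]$ is isogenous to a product of isoclinic groups, one for each slope. The algebra $\End^0(A)=\End(A)\otimes\Q$ acts on each of them. Our results are phrased in terms of the following subalgebra.

\begin{definition}
A slope of $A$ is \emph{repeated} if the corresponding isoclinic part is not simple up to isogeny. We write $B_x$ for the algebra of all $b\in\End^0(A)$ that act on each isoclinic part of repeated slope as an element of $\Q_p$. This element may depend on the slope.
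\end{definition}

The study of Hecke orbits in characteristic $p$ began with the theorem of C.-L.~Chai \cite{Ch1} that $\cH_\ell(x)$ is dense in $\mathcal A_g$ whenever $x$ is ordinary and $\ell\ne p$. F.~Oort conjectured that the full symplectic isogeny class of every point $x$ is dense in $\cN(x)$ (\cite{Oo1}, Problem~15). He also conjectured that its prime-to-$p$ part is dense in the central leaf of $x$ \cite{Oo2}. For $\mathcal A_g$ this is a theorem of Chai and Oort, whose discrete part appears in \cite{CO}. For Shimura varieties of Hodge type, the ordinary case is due to P.~van Hoften \cite{vH}, and the general case at odd primes is due to M.~D'Addezio and van Hoften \cite{DvH}. The last paper also treats $\ell$-power orbits for $\ell\neq p$.

To our knowledge, the density problem for the remaining prime $\ell=p$ has been open, even for ordinary abelian surfaces. This is the only prime whose orbits can leave a central leaf. It is also one for which density can fail, as it does for ordinary elliptic curves. The known proofs for $\ell\ne p$ use that the stabilizer of $x$ acts on the formal neighbourhood of $x$ through a large compact group, and this is not so for $\ell=p$.

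We solve the density problem for $\ell=p$, for all primes $p$ and all non-supersingular Newton polygons.

\begin{theorem}\label{Main}
Let $x\in\mathcal A_g(k)$ be non-supersingular. Then $\cH_p(x)$ is Zariski dense in $\cN(x)$ if and only if $B_x=\Q$.
\end{theorem}

For ordinary points this gives the counterpart at $p$ of Chai's theorem.

\begin{corollary}\label{Ord}
Let $g\ge2$ and let $x=(A,\lambda)$ be ordinary. If $A$ is isogenous to a power of an elliptic curve, then $\cH_p(x)$ is finite. Otherwise $\cH_p(x)$ is Zariski dense in $\mathcal A_g$.
\end{corollary}

If no slope is repeated, then $B_x=\End^0(A)\ne\Q$, and no orbit in $\cN(x)$ is dense. One repeated slope is enough for density at sufficiently general points:

\begin{corollary}\label{Gen}
Assume that $A$ has a repeated slope. Assume also that $\End^0(A)$ is a CM field $F$ of degree $2g$ whose only subfields are $\Q$, $F$, and the maximal totally real subfield $F^+$. Then $\cH_p(x)$ is Zariski dense in $\cN(x)$.
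\end{corollary}

For non-ordinary $x$ with $B_x\ne\Q$, we show that the orbit lies in a proper closed subset defined by extra endomorphisms. We do not determine its closure in that case.

\medskip
The paper is arranged as follows. Section~\ref{Dev} proves the necessity of the condition $B_x=\Q$. It then introduces the Igusa variety $\Ig$ over a central leaf $C\subseteq\cN(x)$, with its action of a $p$-adic group $J$, and reduces the sufficiency to the setting below.

\begin{situation}\label{Basic}
The point $x$ is not supersingular and $B_x=\Q$. We are given a point $\tilde x\in\Ig(k)$ defined by $x$, and an irreducible component $W$ of the Zariski closure of $J\tilde x$ that passes through $\tilde x$. We have to show that $W$ maps onto $C$.
\end{situation}

In Section~\ref{Mon} we show that the monodromy along $W$ is as large as possible. This step follows the pattern of \cite{Ch2} and \cite{vH}, and it relies on D'Addezio's parabolicity theorem \cite{DA2}.

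Section~\ref{Act} concerns the unipotent formal group $\cU$ that acts on $\Ig$. This action is due to A.~Caraiani and P.~Scholze \cite{CS}, and it provides the generalized Serre--Tate coordinates of \cite{DvH}. The main new step is Proposition~\ref{Key}, which produces elements of $\cU$ that stabilize $W$. It is an algebraic analogue of the arguments with leafwise measures in homogeneous dynamics (see \cite{EK}), and it takes the place of the rigidity theorems of Chai and Oort. Theorem~\ref{Main} is proved in Section~\ref{Proof}, and the corollaries in Section~\ref{Cons}.

\section{D\'evissage to the Basic Situation}\label{Dev}

Throughout, $x$ is not supersingular. A \emph{$p$-isogeny} of abelian schemes is a quasi-isogeny that becomes an isomorphism once $p$ is inverted. From now on, quasi-isogenies between polarized objects are required to preserve the polarizations exactly.

\subsection{Igusa varieties}\label{Igusa}
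Let $\X=\prod_s\X_s$ be a completely slope divisible, principally quasi-polarized $p$-divisible group over $k$ with the Newton polygon of $x$, where $\X_s$ is isoclinic of slope $s$. We add a symplectic level structure of some level $\ge3$ prime to $p$, which we omit from the notation. Let $C$ be the central leaf of $\X$. It is smooth \cite{Oo2} and irreducible \cite{CO}, and the universal $p$-divisible group over it has a slope filtration.

Let $\Ig\to C$ be the scheme of isomorphisms from this quasi-polarized $p$-divisible group to $\X$. Let $\Gamma$ be the profinite group of automorphisms of $\X$ over $k$. We use two facts from \cite{CS}, Section~4.3.

\begin{itemize}
\item[(a)] The scheme $\Ig$ is perfect, and it is a pro-\'etale $\Gamma$-torsor over the perfection of $C$.
\item[(b)] The scheme $\Ig$ also classifies polarized abelian schemes $A'$ up to $p$-isogeny, equipped with a quasi-isogeny $\psi\colon A'[p^\infty]\to\X$. Hence the group functor $\mathcal J$ of self-quasi-isogenies of $\X$ acts on $\Ig$.
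\end{itemize}

Let $V=\bigoplus_sV_s$ be the rational covariant Dieudonn\'e module of $\X$. It is a symplectic vector space over $\breve\Q_p$. When dealing with algebraic groups that act on $V$, we extend scalars to an algebraic closure $\Lambda$ of $\breve\Q_p$. The group $J=\mathcal J(k)$ is the group of $\Q_p$-points of a reductive group $\mathbf J$ with
\[
\mathbf J_\Lambda=\prod_{s<1/2}\GL(V_s)\times\Sp(V_{1/2}).
\]
The factor $\SL(V_s)$ or $\Sp(V_{1/2})$ of $\mathbf J^{\rm der}$ is isotropic over $\Q_p$ precisely when its slope is repeated. Let $H=\prod_iH_i\subseteq J$ be the group of $\Q_p$-points of the product of the isotropic factors. Let $S_0$ be the maximal split torus in the centre of $\mathbf J$. Then $H$ is normal in $J$, and $HS_0(\Q_p)$ is cocompact in $J$.

Choose a quasi-isogeny $\psi\colon A[p^\infty]\to\X$, and put $\tilde x=(A,\psi)\in\Ig(k)$. Through $\psi$, the algebra $B_x$ is the commutant of $H$ in $\End^0(A)$.

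\subsection{Two reductions}

\begin{lemma}\label{Nec}
If $B_x\ne\Q$, then $\cH_p(x)$ is not dense in $\cN(x)$.
\end{lemma}

\begin{proof}
Each point of $\cH_p(x)$ receives a $p$-isogeny from $x$ or from its Frobenius twist, according to the parity of the exponent $n$. The two cases are alike, so consider a $p$-isogeny $f\colon A\to A'$.

There is an integer $c$ such that every point $A'$ of $\cN(x)$ admits a quasi-isogeny $\psi'\colon A'[p^\infty]\to\X$ with $p^c\psi'$ and $p^c\psi'^{-1}$ integral (\cite{RZ}; \cite{Oo2}, Theorem~5.3). Let $b\in B_x\setminus\Q$. Under $\psi'$, the element $fbf^{-1}$ corresponds to $jbj^{-1}$, where $j=\psi'f\psi^{-1}\in J$. As $b$ commutes with the cocompact subgroup $HS_0(\Q_p)$, these conjugates form a bounded set. Hence there is an integer $m\ge1$, independent of $f$, such that $b'=mfbf^{-1}$ lies in $\End(A')$.

The norm of $b'$ for the Rosati form does not depend on $f$. The triples $(A',\lambda',b')$ with $b'\notin\Z$ of given norm are parametrized by a scheme of finite type. The stratum $\cN(x)$ is irreducible and has full $\ell$-adic monodromy (\cite{CO}, \cite{Ch2}), so its geometric generic point has endomorphism ring $\Z$. Thus the orbit lies in a constructible set that misses the generic point.
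\end{proof}

\begin{lemma}\label{Red}
If $J\tilde x$ is dense in $\Ig$, then $\cH_p(x)$ is dense in $\cN(x)$.
\end{lemma}

\begin{proof}
Let $x'=(A',\lambda')\in\cN(x)(k)$, and choose a quasi-isogeny $\rho\colon\X\to A'[p^\infty]$. To a point $(A'',\psi'')$ of $\Ig$ we attach the member of its $p$-isogeny class for which $\rho\psi''$ is an isomorphism. This defines a morphism $\Ig\to\cN(x)$. Its image contains $x'$, and it maps $J\tilde x$ into $\cH_p(x)$. Hence $x'$ is in the closure of $\cH_p(x)$.
\end{proof}

\subsection{The component $W$ and its stabilizer}\label{Comp}
Let $\tilde Z$ be the reduced closure of $J\tilde x$ in $\Ig$. It is stable under $\Gamma$, so it is the set-theoretic preimage of a reduced closed subscheme $Z\subseteq C$. Replacing $\tilde x$ by a $J$-translate does not change $B_x$. We may therefore assume that $\tilde x$ lies over a smooth point of $Z$.

Choose an affine open neighbourhood $C^\circ\subseteq C$ of this point such that $Z^\circ=Z\cap C^\circ$ is smooth and connected. Let $W$ be the unique irreducible component of $\tilde Z$ through $\tilde x$, and let $W^\circ$ be its part over $Z^\circ$. Let $K$ be the function field of $W$, and let $\Omega$ be an algebraic closure of $K$.

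Let $\Pi'$ be the stabilizer of $W$ in $J$, and put $\Pi=\Pi'\cap\Gamma$. The group $\Pi$ is the Galois group of $W^\circ$ over the perfection of $Z^\circ$. It is closed, and so $\Pi'$ is closed. Since $\Gamma$ has only finitely many orbits on the components of $\tilde Z$,
\begin{equation}\label{cocpt}
\Gamma\backslash J/\Pi'\ \text{ is finite.}
\end{equation}
The points of $J\tilde x$ on $W$ lie over a dense subset of $Z^\circ$, so they are dense in $W$. They form the orbit $\Pi'\tilde x$, because $\tilde x$ lies on only one component.

\begin{lemma}\label{Units}
Let $\Sigma\subseteq\Pi'$ be the stabilizer of $\tilde x$. Then $J=\mathcal KH\Sigma$ for some compact set $\mathcal K$.
\end{lemma}

\begin{proof}
Let $\pi$ be the Frobenius endomorphism of a model of $x$ over a finite field. Let $T$ be the algebraic group over $\Q$ of those $t\in\Q[\pi]^\times$ with $tt^*=1$, where $*$ is the Rosati involution. As $T(\mathbb R)$ is compact, every $p$-arithmetic subgroup of $T(\Q)$ is cocompact in $T(\Q_p)$. A sufficiently small one consists of $p$-isogenies that respect the level structure, and so it lies in $\Sigma$. The slope projectors belong to $\Q_p[\pi]$, whence $S_0(\Q_p)\subseteq T(\Q_p)$. The Lemma follows from the cocompactness of $HS_0(\Q_p)$.
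\end{proof}

If $W$ maps onto $C$, then $Z=C$ and $\tilde Z=\Ig$. By Lemmas~\ref{Nec} and~\ref{Red}, it thus remains to treat the Basic Situation~\ref{Basic}. We assume $B_x=\Q$ until the end of Section~\ref{Proof}. In particular $H\neq1$, as $\pi\notin\Q$.

\section{Monodromy}\label{Mon}

\subsection{Monodromy groups of $F$-isocrystals}\label{Facts}
We descend $Z^\circ$ and its abelian scheme to a finite field. Let $M$ be the overconvergent $F$-isocrystal of this abelian scheme. Let $\mathbf A\subseteq\GL(V)$ be the identity component of the arithmetic monodromy group of $M$.

Let $E$ be the endomorphism algebra of the abelian variety over $\Omega$. It embeds into $\End^0(A)$ by specialization, compatibly with the two actions on $V$. We use the following results.

\begin{itemize}
\item[(i)] The group $\mathbf A$ is reductive and contains the slope cocharacter $\nu$. Its derived group is the identity component of the geometric monodromy group of $M$ (\cite{Pa}; \cite{DA1}; \cite{DA2}, Section~5).
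\item[(ii)] The commutant of $\mathbf A$ in $\End(V)$ is $E\otimes\Lambda$ (\cite{dJ}, together with \cite{Ke}).
\item[(iii)] The geometric monodromy group of the convergent isocrystal underlying $M$ is the stabilizer of the slope filtration in that of $M$ (\cite{DA2}, Theorem~1.1.1). Its image in $\prod_s\GL(V_s)$ is the Zariski closure of $\Pi$ (\cite{Cr}; \cite{DA2}, Section~3.3).
\end{itemize}

\begin{lemma}\label{Norm}
The group $H$ normalizes $\mathbf A$.
\end{lemma}

\begin{proof}
Consider smooth varieties over finite fields that are dominant and generically finite over our model of $Z^\circ$, with function field embedded in $\Omega$. Passing to such a variety does not change $\mathbf A$. Being reductive, $\mathbf A$ is therefore the group that fixes all horizontal, Frobenius invariant tensors of $M$ defined over such varieties.

Over $\Omega$, the Igusa structure identifies $M$ with the constant isocrystal $V$. A tensor fixed by a power of Frobenius is then a tensor on $V$ itself. An element $\gamma\in\Pi'$ induces an automorphism of $K$, which we extend to $\Omega$. It also induces a $p$-isogeny between the abelian variety and its conjugate, which acts on $V$ as $\gamma$. These data descend to a variety of the kind considered. Hence $\gamma$ permutes the above tensors, and $\Pi'$ normalizes $\mathbf A$.

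By \eqref{cocpt} and \cite{BT}, Proposition~9.3, the Zariski closure of $\Pi'$ contains a maximal split torus of $\mathbf J$ and its positive root groups for some ordering. The normalizer of $\mathbf A$ in $\Sp(V)$ is reductive and is normalized by $\nu$. So its intersection with $\mathbf J_\Lambda$, which is the centralizer of $\nu$, is reductive. In a reductive group, opposite weights of a torus have the same multiplicity. Thus this intersection also contains the negative root groups. The root groups generate $H$.
\end{proof}

\subsection{A criterion for the symplectic group}

\begin{lemma}\label{Lie}
Let $\fg\subseteq\mathfrak{sp}(V)$ be a semisimple Lie algebra over $\Lambda$ that acts irreducibly on $V$. If $\fg$ contains a non-zero element of square zero and rank at most $2$, then $\fg=\mathfrak{sp}(V)$.
\end{lemma}

\begin{proof}
The closure of the adjoint orbit of such an element is a cone. By the Borel fixed point theorem, it contains a highest root vector $e$ of a simple factor. Again $e^2=0$, and $e$ has rank at most $2$. Let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple of this root. The image $P$ of $e$ is the top eigenspace of $h$, so the centralizer $\mathfrak l$ of $h$ acts irreducibly on $P$.

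The algebra $[\mathfrak l,\mathfrak l]$ commutes with $e$ and $f$. It therefore preserves the non-degenerate symmetric form $\langle v,fw\rangle$ on $P$. If $\dim P=2$, irreducibility would force it to act as $\mathfrak{sl}(P)$, which preserves no such form. Hence $e$ has rank $1$.

Identify $\mathfrak{sp}(V)$ with $\mathrm{Sym}^2V$ and write $e=v^2$. Let $v',v''$ lie in the orbit of $v$ under the connected group with Lie algebra $\fg$. The bracket of $v'^2$ and $v''^2$ shows that $\langle v',v''\rangle\,v'v''\in\fg$. The orbit is irreducible and spans $V$, so $\langle v',v''\rangle\ne0$ for general pairs. Thus $v'v''\in\fg$ for all pairs, and these products span $\mathrm{Sym}^2V$.
\end{proof}

\subsection{The monodromy along $W$}

\begin{proposition}\label{Big}
In the Basic Situation we have:
\begin{itemize}
\item[(a)] The geometric monodromy group of the convergent isocrystal on $Z^\circ$ is the full stabilizer of the slope filtration in $\Sp(V)$.
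\item[(b)] The group $\Pi$ contains an open subgroup of $\mathbf J^{\rm der}(\Q_p)$.
\item[(c)] The group $\Pi'$ contains $H$.
\end{itemize}
\end{proposition}

\begin{proof}
We first show that $E=\Q$. By Lemma~\ref{Norm} and (ii), the connected algebraic group underlying $H$ normalizes $E\otimes\Lambda$. It thus commutes with the centre of $E$. So this centre lies in $B_x=\Q$, and we can write
\[
V=V'\otimes V'',\qquad E\otimes\Lambda=\End(V''),
\]
with $\mathbf A$ acting irreducibly on $V'$. As $H$ is simply connected, its action is a tensor product of actions on $V'$ and $V''$. As $\nu$ factors through $\mathbf A$, we have $V_s=V'_s\otimes V''$ for each $s$.

Suppose that a factor $H_i$ acts non-trivially on $V''$. Then it acts non-trivially on every $V_s$. Since $x$ is not supersingular, there are exactly two slopes $s$ and $1-s$, and $H_i$ is a form of $\SL(V_s)$. Comparing dimensions shows that $V'_s$ and $V'_{1-s}$ are lines. Hence $V''$ is both the standard representation and its dual, and $\dim V''=\dim V'=2$. Then $\SL(V')\times\SL(V'')$ preserves the symplectic form of $V$. This is impossible, since the only invariant bilinear forms on $V'\otimes V''$ are symmetric. So $H$ commutes with $E$, and $E\subseteq B_x=\Q$.

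It follows that $\mathbf A^{\rm der}\subseteq\Sp(V)$ acts irreducibly. It is then the identity component of its normalizer in $\Sp(V)$, and so it contains $H$. The Lie algebra of $\SL(V_s)$ or of $\Sp(V_{1/2})$ contains a non-zero element of square zero and of rank at most $2$ on $V$. Lemma~\ref{Lie} gives $\mathbf A^{\rm der}=\Sp(V)$. Now (a) follows from (i) and (iii).

By (iii), $\Pi$ is Zariski dense in $\mathbf J$. A linear Lie algebra has the same derived algebra as its algebraic hull, and this gives (b).

The group $\Pi'\cap H_i$ is open in $H_i$, and it is normalized by the cocompact subgroup $\Pi'$ of $J$. It is not compact, because a compact open subgroup has compact normalizer in the adjoint group. By a theorem of Tits (see \cite{Pr}), every proper open subgroup of $H_i$ is compact. This proves (c).
\end{proof}

\subsection{Invariant rational functions}
The next statement is a form of the Mautner phenomenon.

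\begin{corollary}\label{Mautner}
Let $N\subseteq H$ be a subgroup such that $N\cap H_i$ is unbounded for every $i$. Then $K^N=k$.
\end{corollary}

\begin{proof}
Let $f\in K^N$. Its stabilizer $\Pi_f$ is open in $\Pi'$, since $f$ is defined at a finite level of the Igusa tower. By the theorem of Tits just quoted, $\Pi_f$ contains $H$. By Lemma~\ref{Units}, $\Pi'=(\mathcal K\cap\Pi')H\Sigma$. As $H$ is normal, the set $\Pi_f\backslash\Pi'/\Sigma$ is finite. So $f$ takes only finitely many values on the dense set $\Pi'\tilde x$, and it is constant.
\end{proof}

\section{The action of the formal group $\cU$}\label{Act}

\subsection{The structure of $\cU$}\label{Struct}
Let $s_1<\dots<s_r$ be the slopes. Let $\fu\subseteq\mathfrak{sp}(V)$ be the algebra of elements that strictly raise slopes, and let $\fu=\bigoplus_\delta\fu_\delta$ be its decomposition into weight spaces of $S_0$. Each $\fu_\delta$ is a copy of some $\Hom(V_{s_i},V_{s_j})$ with $i<j$, or of its symmetric part if $s_i+s_j=1$. We call $j-i$ the \emph{height} of $\delta$.

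Each $\fu_\delta$ is absolutely irreducible under $\mathbf J^{\rm der}$. A weight of height $h+1\ge2$ is a sum $\delta+\alpha$ of weights of heights $h$ and $1$ with $[\fu_\delta,\fu_\alpha]\ne0$.

For a ring $R$, let $R[[z^{1/p^\infty}]]$ be the ring of series in finitely many variables $z_1,z_2,\dots$ with exponents in $\Z[1/p]_{\ge0}$ that have only finitely many terms below each total degree. Let $O$ be the valuation ring of the completed algebraic closure of $\Omega((t))$. A non-zero element of $\Omega[[z^{1/p^\infty}]]$ has a non-zero value at some point with coordinates in the maximal ideal of $O$. We use two further facts.

\begin{itemize}
\item[(a)] We have $\mathcal J=\cU\rtimes J$, with $\cU\cong\Spf k[[z^{1/p^\infty}]]$. The logarithm identifies $\cU$, $J$-equivariantly, with the universal cover $\fU=\varprojlim_p\mathcal G$ of a connected $p$-divisible group $\mathcal G$ whose isocrystal is $\fu$ (\cite{CS}, Sections~4.1 and~4.2; see also \cite{DvH}, Section~4).
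\item[(b)] Dieudonn\'e theory gives an injection $\fU(O)\to\fu\otimes B^+_{\rm cris}$ that respects brackets and the action of $J$ (\cite{SW}, Theorem~A). Here $B^+_{\rm cris}$ is Fontaine's ring for $O/tO$. It is a domain, and we write $L$ for its fraction field.
\end{itemize}

The decompositions of $\fu$ under split tori of $\mathbf J$ induce product decompositions of $\fU$, for which we use the same subscripts. We write $\fU_{>h}$ for the part of height greater than $h$, and $\cU_{>h}$ for its exponential. From (b) and Proposition~\ref{Big}~(b) we get:

\begin{lemma}\label{Span}
A $\Pi$-stable subset of $\fU_\delta(O)$ that contains a non-zero element spans $\fu_\delta\otimes L$.\qed
\end{lemma}

\subsection{Incident pairs}\label{Pairs}
Let $f$ be a function on $\Ig$ that is regular at the generic point $y$ of $W$. Pulling back by the action gives a series $f(uy)\in K[[z^{1/p^\infty}]]$, where $z$ stands for the coordinates of $u\in\cU$. Let $\mathfrak a$ be the ideal generated by these series for all $f$ that vanish on $W$.

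An \emph{incident pair} $(y,u)$ consists of a $k$-embedding $y\colon K\to\Omega$ and an element $u\in\cU(O)$ at which $\mathfrak a$ vanishes. In other words, $y$ is a geometric generic point of $W$, and $uy$ lies on $W$. If $(y,u)$ is incident and $\gamma\in\Pi'$, then $(\gamma y,\gamma u\gamma^{-1})$ is incident.

\begin{lemma}\label{Def}
Let $T$ be $C^\circ$ or $Z^\circ$, and let $y\in W(\Omega)$ be generic. Let $(R_0,\mathfrak m)$ be the completed local ring of $T_\Omega$ at the image of $y$, and let $R_1$ be its completed perfection. Let $y'\in\Ig(R_1)$ be the lift of the tautological point of $T$ that specializes to $y$. Then $y'=uy$ for some $u\in\cU(R_1)$.
\end{lemma}

\begin{proof}
The lift $y'$ exists and is unique by Subsection~\ref{Igusa}~(a). By the rigidity of quasi-isogenies, the identity of the closed fibre lifts uniquely to a $p$-isogeny $\rho$ over $R_0/\mathfrak m^n$, from the constant abelian scheme to the universal one. Let $\psi_y$ and $\psi_{y'}$ be the two Igusa structures. Over $R_1/\mathfrak m^nR_1$ put
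\begin{equation}\label{ueq}
u=\psi_{y'}\circ\rho\circ\psi_y^{-1}.
\end{equation}
These elements are compatible as $n$ varies, and they are trivial at the closed point. So they define $u\in\cU(R_1)$. Subsection~\ref{Igusa}~(b) gives $y'=uy$.
\end{proof}

The following is close to a special case of \cite{DvH}, Theorem~II. We give a direct argument.

\begin{lemma}\label{Nonsplit}
For each weight $\alpha$ of height $1$ there is an incident pair $(y,u)$ such that the $\alpha$-component of $\log u$ is non-zero.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{Def} with $T=Z^\circ$. Then $y'$ lies on $W$, so every continuous $\Omega$-homomorphism $R_1\to O$ produces an incident pair. It suffices to show that the $\alpha$-component of $\log u\in\fU(R_1)$ is non-zero. Suppose that it is zero.

Let $s_i,s_{i+1}$ be adjacent slopes that define $\alpha$. Let $Y$ be the corresponding two-step subquotient of the slope filtration over $Z^\circ$. Then $u$ acts trivially on this subquotient. By \eqref{ueq}, the quasi-isogeny that $\rho$ induces on it is an isomorphism over $R_1/\mathfrak m^nR_1$. By faithful flatness it is one over $R_0/\mathfrak m^n$. So $Y$ is constant over $R_0$, and its slope filtration splits there.

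The slope filtration also splits over the perfection of $Z^\circ$. The two splittings agree over $R_1$, by uniqueness. Hence the matrix coefficients of the projector on the Hopf algebra of each $Y[p^n]$ lie in $\mathcal O(Z^\circ)^{\rm perf}\cap R_0$. A rational function on $Z^\circ$ that is not a $p$-th power has non-zero differential, so it is not a $p$-th power in $R_0$. As $Z^\circ$ is normal, this intersection is $\mathcal O(Z^\circ)$. Thus $Y$ splits over $Z^\circ$, contrary to Proposition~\ref{Big}~(a).
\end{proof}

\subsection{The stabilizer of $W$ in $\cU$}\label{Stab}
Write $W^\circ=\Spec R$, and choose a $k$-basis $(e_a)$ of $R$. For $f$ in the ideal $I$ of $Z^\circ$ in $C^\circ$, we expand
\begin{equation}\label{expand}
f(uy)=\sum_a e_a(y)\,f_a(u),\qquad f_a\in k[[z^{1/p^\infty}]].
\end{equation}
Let $\cS\subseteq\cU$ be the closed formal subscheme defined by all the $f_a$. A point $u$ of $\cU$ belongs to $\cS$ if and only if the translate $uW^\circ$ maps into $Z^\circ$. In particular, $\cS$ is stable under left multiplication by those points of $\cU$ that are automorphisms of $\X$, since these do not change the map to $C$.

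\begin{lemma}\label{Group}
The set $\cS(O)$ is a subgroup of $\cU(O)$ normalized by $\Pi$.
\end{lemma}

\begin{proof}
Let $u\in\cS(O)$. The completed tensor product $R\hat\otimes_kO$ is perfect, hence reduced. So $u$ maps $W^\circ_O$ into the reduced preimage of $Z^\circ$. In that preimage $W^\circ$ is a connected component, and its ideal is generated by idempotents. The pull-back of such an idempotent vanishes modulo the maximal ideal of $O$, and is therefore zero.

Thus $\cS(O)$ is the set of $u$ that map $W^\circ_O$ into itself. It is a closed submonoid normalized by $\Pi$. It is a group because $u^{-1}=\lim_nu^{p^n-1}$.
\end{proof}

\subsection{Producing elements of the stabilizer}

\begin{proposition}\label{Key}
For each weight $\alpha$ of height $1$ there is an element of $\cS(O)$ whose logarithm lies in $\fU_\alpha(O)\oplus\fU_{>1}(O)$ and has non-zero $\alpha$-component.
\end{proposition}

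\begin{proof}
\emph{Step 1: a simple root.} Let $S$ be a maximal split torus of $\mathbf J$. Its non-zero weights on $\mathfrak{sp}(V)$ form a root system of type $C$ or $BC$. Choose a positive system that contains the weights of $\fu$. One of the simple roots, say $\beta$, occurs in $\fu_\alpha$. Choose a cocharacter $\mu$ of $S$ that kills $\beta$ and is positive on the other simple roots. Its weights on $\fu$ are non-negative, and its fixed part is $\fu_\beta\oplus\fu_{2\beta}$. The second summand may be zero. Put
\[
\cU'=\exp(\fU_\beta\oplus\fU_{2\beta}).
\]
We choose the coordinates $z$ so that $\cU'$ is the locus where some of them, together with all their $p$-power roots, vanish.

Let $N\subseteq H$ be the group generated by the negative root groups of $J$. A positive root $\epsilon$ of $\mathbf J$ does not involve $\beta$, so neither $\beta-\epsilon$ nor $2\beta-\epsilon$ is a root or zero. Hence $N$ centralizes $\cU'$. It meets every $H_i$ in an unbounded subgroup, so $K^N=k$ by Corollary~\ref{Mautner}.

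\medskip
\emph{Step 2: the restriction of $\mathfrak a$ to $\cU'$ is defined over $k$.} Fix $d>0$. Let $P_d$ be the $k$-vector space of functions on $\cU'$ modulo terms of degree $\ge d$. Let $\mathfrak a_d\subseteq K\otimes_kP_d$ be the image of $\mathfrak a$.

For $n\in N$, the substitution $(y,u)\mapsto(ny,nun^{-1})$ preserves $\mathfrak a$. On $K\otimes_kP_d$ it acts through the first factor only. Thus $\mathfrak a_d$ is a $K$-subspace that is stable under a group of automorphisms of $K$ with fixed field $k$. Such a subspace is spanned by elements of $P_d$.

Now let $f\in I$. The series \eqref{expand} lies in $\mathfrak a$, and the $e_a$ are linearly independent over $k$. So the image of each $f_a$ in $P_d$ lies in $\mathfrak a_d$. This means that there is an element
\begin{equation}\label{Feq}
F=f_a+G+G'\in\mathfrak a,
\end{equation}
where $G$ is a finite $K$-linear combination of monomials that vanish on $\cU'$, and all terms of $G'$ have degree $\ge d$.

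\medskip
\emph{Step 3: contraction.} The $\alpha$-components of $\log u$, for all incident pairs $(y,u)$, form a $\Pi$-stable set. By Lemmas~\ref{Nonsplit} and~\ref{Span} they span $\fu_\alpha\otimes L$. So we can choose an incident pair $(y,u)$ such that the $\beta$-component of $\log u$ is non-zero.

After replacing $\mu$ by a multiple, we have $\mu(p)=\zeta\eta$ with $\zeta\in S_0(\Q_p)$ and $\eta\in H$. By \eqref{cocpt}, two powers of the central element $\zeta$ lie in the same double coset. Hence $\zeta^mc\in\Pi'$ for some $m\ge1$ and $c\in\Gamma$. By Proposition~\ref{Big}~(c),
\[
\gamma_n=\mu(p)^{mn}c^n=\eta^{mn}(\zeta^mc)^n\in\Pi'.
\]
So the pairs $(y_n,u_n)=(\gamma_ny,\gamma_nu\gamma_n^{-1})$ are incident. Let $n$ tend to infinity through the factorials. Then $c^n\to1$, and $\mathrm{Ad}(\gamma_n)$ tends to the projector onto $\fu_\beta\oplus\fu_{2\beta}$. Hence $u_n$ converges to an element $u_\infty\in\cU'(O)$ whose logarithm has non-zero $\beta$-component.

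It remains to show that $u_\infty\in\cS(O)$. Write $\|u\|<1$ for the largest absolute value of a coordinate of $u$. We evaluate \eqref{Feq} at $(y_n,u_n)$, where it vanishes. All coefficients take values in $\Omega$, so they have absolute value at most $1$, whatever $y_n$ is. Therefore $G(y_n,u_n)\to0$ and $|G'(y_n,u_n)|\le\|u_n\|^d$. In the limit,
\[
|f_a(u_\infty)|\le\|u_\infty\|^d .
\]
As $d$ is arbitrary, $f_a(u_\infty)=0$ for all $f\in I$ and all $a$.
\end{proof}

\section{Proof of Theorem~\ref{Main}}\label{Proof}

\subsection{Leading terms}
For a weight $\delta$ of height $h$, consider those $u\in\cS(O)$ with $\log u\in\fU_\delta(O)\oplus\fU_{>h}(O)$. Let $\Theta_\delta$ be the set of $\delta$-components of their logarithms. By Lemma~\ref{Group}, it is a $\Pi$-stable subgroup of $\fU_\delta(O)$.

\begin{lemma}\label{Lead}
We have $\Theta_\delta\ne0$ for every $\delta$.
\end{lemma}

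\begin{proof}
For height $1$ this is Proposition~\ref{Key}. Write a weight of larger height as $\delta+\alpha$, with $\alpha$ of height $1$ and $[\fu_\delta,\fu_\alpha]\ne0$. By induction and Lemma~\ref{Span}, the sets $\Theta_\delta$ and $\Theta_\alpha$ span $\fu_\delta\otimes L$ and $\fu_\alpha\otimes L$. So they contain elements with non-zero bracket. Taking commutators in $\cS(O)$ shows that this bracket lies in $\Theta_{\delta+\alpha}$.
\end{proof}

\begin{lemma}\label{All}
We have $\cS(O)=\cU(O)$.
\end{lemma}

\begin{proof}
We argue by descending induction on the height. Assume that $\cU_{>h}(O)\subseteq\cS(O)$, and let $\delta$ have height $h$. We must show that $\Theta_\delta=\fU_\delta(O)$.

Let $\mathcal T\subseteq\fU_\delta$ be the locus of those $v$ for which the whole coset $\exp(v)\,\cU_{>h}$ lies in $\cS$. It is a closed formal subscheme. Its equations are the coefficients of the $f_a$ with respect to the coordinates of $\cU_{>h}$. The induction hypothesis gives $\mathcal T(O)=\Theta_\delta$.

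Write $\fU_\delta$ as the universal cover of a connected $p$-divisible group $\mathcal G_\delta$. Then $\fU_\delta\to\mathcal G_\delta$ is a faithfully flat torsor under the Tate module scheme $T_p\mathcal G_\delta$. It is bijective on $O$-points. After scaling by a power of $p$, we may assume that $\exp(T_p\mathcal G_\delta)$ consists of automorphisms of $\X$. By Subsection~\ref{Stab}, $\mathcal T$ is then stable under translation by $T_p\mathcal G_\delta$. It therefore descends to a closed formal subscheme $\mathcal T_0$ of the noetherian formal group $\mathcal G_\delta$.

The $O$-points of $\mathcal T_0$ form a group. Hence its reduction is a reduced closed formal subgroup of $\mathcal G_\delta$. Such a subgroup is smooth, and multiplication by $p$ is finite on it, so it is $p$-divisible. Its isocrystal is a subspace $\fu'\subseteq\fu_\delta$ with $\Theta_\delta\subseteq\fu'\otimes L$. Lemmas~\ref{Lead} and~\ref{Span} give $\fu'=\fu_\delta$. Thus $\mathcal T_0=\mathcal G_\delta$ and $\Theta_\delta=\fU_\delta(O)$.
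\end{proof}

\subsection{End of the proof}
By Lemma~\ref{All}, all the series $f_a$ vanish identically. Apply Lemma~\ref{Def} with $T=C^\circ$. For $f\in I$, equation \eqref{expand} gives $f(y')=f(uy)=0$. So $f$ vanishes in a completed local ring of $C^\circ_\Omega$. As $C$ is smooth and irreducible, $f=0$. Hence $Z=C$, and $J\tilde x$ is dense in $\Ig$. By Lemma~\ref{Red}, the condition $B_x=\Q$ implies that $\cH_p(x)$ is dense in $\cN(x)$. The converse is Lemma~\ref{Nec}.\qed

\section{Ordinary points and other examples}\label{Cons}

\subsection{Proof of Corollary~\ref{Ord}}
As $g\ge2$, the slopes $0$ and $1$ are both repeated. Suppose that $b\in B_x\setminus\Q$. It acts on the two isoclinic parts by scalars $a,a'\in\Q_p$. Its characteristic polynomial $(X-a)^g(X-a')^g$ is rational, so $a\ne a'$, and $(X-a)(X-a')$ is rational.

The element $b$ acts on the Serre--Tate canonical lift of $A$, and it acts on the Lie algebra of this lift as a scalar. Over $\mathbb C$, it follows that $\Q(b)$ is an imaginary quadratic field that acts on the Lie algebra through one embedding. The rational period lattice is a $g$-dimensional vector space over this field. So the lift is isogenous to the $g$-th power of an elliptic curve, and so is $A$. Thus if $A$ is not isogenous to such a power, then $B_x=\Q$, and Theorem~\ref{Main} gives density.

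Conversely, let $A$ be isogenous to a power of an elliptic curve. A non-scalar endomorphism of the curve gives an element $b$ as above. By the proof of Lemma~\ref{Nec}, the orbit lifts to a set of points $(A',\lambda',b')$ in a scheme of finite type. On a deformation of such a triple, the Serre--Tate parameters satisfy $q^{m(a-a')}=1$. These points are therefore isolated, and there are finitely many of them.\qed

\subsection{Proof of Corollary~\ref{Gen}}
The point $x$ is not supersingular, as $\End^0(A)$ is commutative. If $B_x\ne\Q$, then $F^+\subseteq B_x$. Let $s$ be a repeated slope. The field $F^+$ is fixed by the Rosati involution, so it acts on $V_s$ and on $V_{1-s}$ through the same character. But $V_s+V_{1-s}$ has dimension at least $4$, while every eigenspace of $F^+$ on $V$ has dimension $2$. Hence $B_x=\Q$, and Theorem~\ref{Main} applies.\qed

\begin{example}
Let $A$ be a simple abelian threefold over $k$. Then $\cH_p(x)$ is dense in $\cN(x)$ if and only if the $p$-rank of $A$ is positive.

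For $p$-rank $0$ the slopes are $1/3$ and $2/3$, and neither is repeated. For $p$-rank $3$ we use Corollary~\ref{Ord}. In the other two cases let $b\in B_x$. Since $A$ is simple, all eigenvalues of $b$ on $V$ have the same multiplicity $6/e$, where $e=[\Q(b):\Q]$.

For $p$-rank $1$, the element $b$ is a scalar on the $4$-dimensional space $V_{1/2}$, so $e=1$. For $p$-rank $2$, the algebra $\End^0(A)$ is a CM field, and $b$ is a scalar on each of the planes $V_0$ and $V_1$. Thus $e\le3$. If $e=3$, then $\Q(b)$ is totally real and the two scalars agree, which gives an eigenvalue of multiplicity at least $4$. If $e=2$, then the two scalars must differ, and their eigenspaces split the simple isocrystal $V_{1/2}$. Both are impossible, so $B_x=\Q$.
\end{example}

\end{document}
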